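\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\grad}{\nabla}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Id}{\mathrm I}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}

\title{Optimal upper bounds for the Landau equation with very soft potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the homogeneous Landau equation in $\R^3$ for all very soft potentials $\gamma\in[-3,-2)$, including the Coulomb case. We prove that $\|f(t,\cdot)\|_{L^\infty}\le C t^{-3/2}|\log t|^{-(10+3\gamma)/4}$ for small $t$, and that the norm stays bounded afterwards, with constants determined by the initial mass, energy and entropy. Both exponents are optimal. Without any entropy bound, the estimate $C(1+t^{-3/2})$ holds provided that the initial mass is not concentrated at one point. This gives a global classical solution starting from any finite measure of finite energy other than a point mass. The main tool is a local estimate for the Fisher information which does not require the diffusion to be uniformly elliptic.
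\end{abstract}

\maketitle

\section{Introduction}

This article determines the rate at which solutions of the homogeneous Landau equation
\begin{equation}\label{e:landau}
f_t=Q(f,f),\qquad Q(h,g):=A[h]:D^2g+\bar c[h]\,g,
\end{equation}
become bounded. The unknown $f(t,v)\ge0$ is a density of particles with velocity $v\in\R^3$, and
\[
A[h](v)=\int_{\R^3}|v-w|^{\gamma+2}\,\Pi(v-w)\,h(w)\dd w,\qquad \Pi(z)=\Id-\frac{z\otimes z}{|z|^2},\qquad \bar c[h]=-\partial_{ij}A_{ij}[h].
\]
We consider \emph{very soft potentials}, $\gamma\in[-3,-2)$. We have $\bar c[h]=2(\gamma+3)|\cdot|^\gamma*h$ for $\gamma>-3$, and $\bar c[h]=8\pi h$ in the Coulomb case $\gamma=-3$.

Our estimates are a priori estimates. By a \emph{solution} we mean one that is smooth and positive for $t>0$, bounded on bounded time intervals, continuous in $t\geq 0$ with values in $L^1$, with constant mass and energy and nonincreasing entropy. By \cite[Theorem 1.2]{GS}, every nonzero $0\le f_0\in C_c^\infty(\R^3)$ is the initial value of a global solution of this kind.

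Here is our main theorem.

\begin{thm}\label{t:main}
Let $\gamma\in[-3,-2)$ and let $f$ be a solution of \eqref{e:landau} whose initial value satisfies
\[
\int_{\R^3}f_0\dd v\ge M_1>0,\qquad \int_{\R^3}(1+|v|^2)f_0\dd v\le E_0,\qquad \int_{\R^3}f_0\log f_0\dd v\le H_0 .
\]
Then
\[
f(t,v)\le\begin{cases}C\,t^{-3/2}\left(\log\frac2t\right)^{-\frac{10+3\gamma}4}&\text{if }0<t\le1,\\ C&\text{if }t\ge1,\end{cases}
\]
where $C$ depends on $\gamma$, $M_1$, $E_0$ and $H_0$ only.
\end{thm}

For the Coulomb potential the rate is $t^{-3/2}|\log t|^{-1/4}$. Proposition \ref{p:sharp} shows that, for every $\gamma\in[-3,-2)$ and every small $t$, the bound is attained up to a constant factor.

The entropy is responsible for the logarithm only. We can replace it with the condition
\begin{equation}\label{e:ND}
\int_{|w-v|>r_0}f(t,w)\dd w\ge m_0\qquad\text{for all }v\in\R^3.
\end{equation}
Some condition of this kind is needed, since arbitrarily narrow Maxwellians are stationary.

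\begin{thm}\label{t:noentropy}
Let $\gamma\in[-3,-2)$ and let $f$ be a solution of \eqref{e:landau} with $\int(1+|v|^2)f_0\dd v\le E_0$. Assume that \eqref{e:ND} holds at $t=0$ for some $r_0\in(0,1]$ and $m_0>0$. Then
\[ f(t,v)\le C\,(1+t^{-3/2})\qquad\text{for all }t>0,\ v\in\R^3,\]
where $C$ depends on $\gamma$, $E_0$, $r_0$ and $m_0$ only.
\end{thm}

\begin{cor}\label{c:measure}
Let $\gamma\in[-3,-2)$ and let $f_0$ be a nonnegative measure with finite mass and energy whose support contains at least two points. There is a function $f\geq 0$ on $(0,\infty)\times\R^3$, $C^1$ in $t$ and $C^2$ in $v$, which satisfies \eqref{e:landau} pointwise, is bounded by $C(1+t^{-3/2})$, and converges weakly to $f_0$ as $t\to0$.
\end{cor}

We do not address the uniqueness of this solution, and we work in dimension three only.

\subsection{Earlier upper bounds}

Silvestre \cite[Theorem 1.2]{S} proved the bound $C(1+t^{-d/2})$ in $\R^d$ for $\gamma\in[-2,0]$, in terms of mass, energy and entropy. He derived it from an estimate for general parabolic inequalities, and showed that the range of exponents in that estimate cannot be enlarged. For $\gamma<-2$ his result is conditional on a weighted $L^p$ bound for the solution. Other conditional estimates are due to Gualdani and Guillen \cite{GG}. Together, \cite{S} and Theorem \ref{t:main} give the bound $C(1+t^{-3/2})$ in $\R^3$ for the whole range $\gamma\in[-3,0]$ under the same hypotheses.

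Guillen and Silvestre \cite{GS} ruled out blow up for very soft potentials by proving that the Fisher information decreases. Ji \cite{Ji} showed that it becomes finite instantly if $f_0$ has finite entropy and $2-\gamma$ moments; see also \cite{DGGL}. Golding, Gualdani and Loher \cite{GGL} treated the Coulomb case with data in a weighted $L^{3/2}$ space, and asked for an $L^\infty$ bound in terms of mass, energy and entropy alone. Xu \cite{Xu} recently answered that question, and his is the closest result to ours. For $\gamma=-3$, \cite[Theorem 1.1]{Xu} bounds $f$ on $[\tau,T]\times\R^3$ by a constant depending on those three quantities and on $\tau$ and $T$, with no rate stated. Our theorems give the optimal rate, cover every very soft potential, and remove the entropy hypothesis.

Cabrera, Gualdani and Guillen \cite{CGG} found that the diffusive part of the Landau--Coulomb equation regularizes at a better power of $t$ than the heat equation, and asked whether the full equation does. Proposition \ref{p:sharp} shows that it does not, even for data of bounded entropy supported in a fixed ball.

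A global bound on the Fisher information does not seem to give the right rate. In the Coulomb case, a bound of size $1/t$ is compatible with a bump of mass $t$ and radius $t$, whose height is $t^{-2}$. We therefore localize the argument of \cite{GS} to arbitrarily small balls. At small scales the ratio between the eigenvalues of $A[f]$ is out of control, and we rely on an averaged ellipticity estimate which holds for every density (Lemma \ref{l:ellipticity}). The local Fisher estimate is proved in Section \ref{s:fisher}. In Section \ref{s:bounds} we apply it at a scale selected by the solution.

Three ideas that we use appear in earlier work. The lifting to $\R^6$ and the inequality \eqref{e:GS} are from \cite{GS}. The use of the remaining dissipation to control $D^2\log f$ is from \cite{Ji}. The lifted identity with a weight, and its comparison with a weight that is constant on collision spheres, are in \cite{Xu} for the weight $(1+|v|^2)^{-1/2}$. That paper also uses the self-interaction of the level sets to compensate for a degenerate direction in a De Giorgi iteration, which we do through a different inequality.

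\subsection{Notation}

Throughout the article,
\[
\kappa=-\gamma-2\in(0,1],\qquad \beta=\frac{2(1-\kappa)}{3-\kappa}\le\min\left(1-\kappa,\tfrac23\right).
\]
Constants implicit in $\lesssim$, $\gtrsim$, $\approx$ and $O(\cdot)$ depend on $\gamma$ only, unless we say otherwise. We write $\jb v=(1+|v|^2)^{1/2}$, $z=v-w$, $\hat z=z/|z|$ and $\Pi=\Pi(z)$. A subscript $*$ means evaluation at $w$. Matrices carry the Frobenius norm, and $M^\circ$ is the traceless part of $M$. The smallest eigenvalue of $A[g]$ is $\lambda[g]$, and
\[
a[g]=|\cdot|^{-\kappa}*g,\qquad b[g]=|\cdot|^{-1-\kappa}*g,\qquad \I_\phi(g)=\int_{\R^3}\phi\,\frac{|\grad g|^2}g\dd v,\qquad \I=\I_1 .
\]
For $g\ge0$ of mass $m$, we have the standard bounds
\begin{equation}\label{e:potentials}
a[g]\lesssim m^{1-\kappa/3}\|g\|_{L^\infty}^{\kappa/3},\qquad |\cdot|^{-\sigma}*g\le m^{1-\sigma/2}\,\I(g)^{\sigma/2}\quad(0\le\sigma\le2).
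\end{equation}
The second one follows from Hardy's inequality for $\sqrt g$ and H\"older's inequality. For any $r,\M>0$, equation \eqref{e:landau} is preserved by the map
\begin{equation}\label{e:scaling}
f\longmapsto\frac{r^3}{\M}\,f\Big(t_0+\frac{r^{2+\kappa}}{\M}\,t,\ v_0+rv\Big).
\end{equation}
We call it the rescaling at $(t_0,v_0)$ with length $r$ and mass $\M$. A solution on $[-T,0]$ means a rescaling of a solution restricted to a compact interval of positive times.

\section{Ellipticity estimates for arbitrary densities}

The eigenvalue $\lambda[g]$ is small when $g$ is concentrated near a line. The next lemma says that it cannot be too small on average with respect to $g$. Note that $\beta=0$ in the Coulomb case.

\begin{lemma}\label{l:ellipticity}
Let $g\ge0$ be bounded, have mass $m>0$, and vanish outside a ball of radius $s$.
\begin{enumerate}
\item[(a)] If $s=1$ and $g\le1$, then $\int g/\lambda[g]\dd v\lesssim m^{-\beta}$.
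\item[(b)] If $\sqrt g\in H^1(\R^3)$, then $\int g/\lambda[g]\dd v\lesssim s^\kappa\,(s^2\I(g)/m)^\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By scaling, we may assume that the ball is $B_1$. For $\theta\in S^2$ and $|x|\le1$, let $P$ be the plane $\{w\cdot\theta=x\}$ and set
\[
p=p(\theta,x)=\int_Pg,\qquad h=h(\theta,x)=\frac1p\int_Pg^2,\qquad \Phi=\sup_\theta\int_{-1}^1h\dd x .
\]
Planes with $p=0$ are omitted from all integrals. In case (a) we have $\Phi\le2$. In case (b), Ladyzhenskaya's inequality $\int_Pg^2\lesssim\int_Pg\int_P|\grad\sqrt g|^2$ gives $\Phi\lesssim\I(g)$. So it suffices to bound the integral by $(\Phi/m)^\beta$.

By Cauchy--Schwarz, a disc in $P$ of area $p/(4h)$ carries at most half of $p$. Hence
\begin{equation}\label{e:plane}
\int_Pg(w)|y-w|^{2\sigma}\dd w\gtrsim p\,(p/h)^\sigma\qquad\text{for all }y\in P,\ \sigma\in[0,1].
\end{equation}
We apply this with $\sigma=1$ on the planes orthogonal to a unit vector $e$. For $v\in B_1$, we get
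\[
A[g](v)e\cdot e\gtrsim\int g(w)|z\times e|^2\dd w\gtrsim\int\frac{p^2}h\dd x\ge\frac{m^2}\Phi=:\lambda_0 .
\]

Now let $\sigma=(1-\kappa)/2$. The integral of $\theta\otimes\theta$ over the great circle orthogonal to $z$ is $\pi\,\Pi(z)$. Therefore $\int_{S^2}\theta\otimes\theta\,\delta(\theta\cdot z)\dd\theta=\pi\,\Pi(z)/|z|$, and
\[
A[g](v)=\frac1\pi\int_{S^2}\theta\otimes\theta\;R_\theta(v)\dd\theta,\qquad R_\theta(v):=\int_{v+\theta^\perp}g(w)|v-w|^{2\sigma}\dd w .
\]
For $v\in B_1$ and any unit vector $e$,
\[
\Big(\int_{S^2}|\theta\cdot e|\dd\theta\Big)^2\le\int_{S^2}(\theta\cdot e)^2(R_\theta+\lambda_0)\dd\theta\int_{S^2}\frac{\dd\theta}{R_\theta+\lambda_0}\lesssim(A[g]e\cdot e)\int_{S^2}\frac{\dd\theta}{R_\theta+\lambda_0}.
\]
Thus $1/\lambda[g]\lesssim\int_{S^2}(R_\theta+\lambda_0)^{-1}\dd\theta$. For each $\theta$, \eqref{e:plane} gives
\[
\int\frac{g}{R_\theta+\lambda_0}\dd v\lesssim\int_{-1}^1\min\Big(\Big(\frac hp\Big)^\sigma,\frac p{\lambda_0}\Big)\dd x\le\int_{-1}^1\Big(\frac h{\lambda_0}\Big)^{\frac\sigma{1+\sigma}}\dd x\lesssim\Big(\frac\Phi m\Big)^{\frac{2\sigma}{1+\sigma}} .
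\]
The last exponent is $\beta$.
\end{proof}

\begin{lemma}\label{l:drift}
If $g>0$ is smooth, with mass $m$ and $\I=\I(g)<\infty$, then
\[ \int_{\R^3}\frac{g\,b[g]^2}{\lambda[g]}\dd v\lesssim m^{1-\kappa/2}\,\I^{1+\kappa/2}.\]
\end{lemma}

\begin{proof}
Let $s_j=2^j(m/\I)^{1/2}$. Write $b[g]=\sum_{j\ge0}b_j$, where $b_0$ is the contribution of $|z|\le s_0$ and $b_j$ is that of $s_{j-1}<|z|\le s_j$. Fix $j$ and cover $\R^3$ by balls $B$ of radius $s_j$ such that the balls $3B$ have bounded overlap. Let $g_B=\chi_B^2g$, where $\chi_B$ is a standard cutoff equal to one on $2B$ and supported in $3B$. Call $m_B$ its mass and $\I_B=\I(g_B)$. Then $\sum_B\I_B\lesssim\I+s_j^{-2}m\lesssim\I$.

By Poincar\'e's inequality, $s_j^2\I_B/m_B\gtrsim1$. Since $\lambda[g]\ge\lambda[g_B]$, Lemma \ref{l:ellipticity} gives
\[ \int_B\frac g{\lambda[g]}\lesssim s_j^\kappa\Big(\frac{s_j^2\I_B}{m_B}\Big)^{\beta'}\qquad\text{for every }\beta'\in[\beta,1].\]
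If $j\ge1$, we use $b_j\lesssim s_j^{-1-\kappa}m_B$ on $B$ and take $\beta'=1$. We get $\int_Bgb_j^2/\lambda[g]\lesssim s_j^{-\kappa}m_B\I_B$. If $j=0$, we use $b_0^2\le m_B^{1-\kappa}\I_B^{1+\kappa}$, which follows from \eqref{e:potentials}, and take $\beta'=1-\kappa$. We get the bound $s_0^{2-\kappa}\I_B^2\lesssim s_0^{-\kappa}m\I_B$. In both cases $\int gb_j^2/\lambda[g]\lesssim s_j^{-\kappa}m\I$. Since $\kappa>0$, we can sum over $j$ by Minkowski's inequality.
\end{proof}

The dissipation of the Fisher information will involve the following quantities. For a symmetric matrix $M$ and a density $h\geq 0$, let
\[
\Gamma[h](v,M)=\int_{\R^3}h(w)|z|^{-\kappa}\min_{\nu\in\R}|\Pi(M-\nu\Id)|^2\dd w,\qquad |M|_\perp=\min_{z\neq0}|\Pi(z) M| .
\]

\begin{lemma}\label{l:algebra}
We have $\Gamma[h](v,M)\gtrsim\lambda[h](v)\,|M^\circ|^2$ and $|M|\lesssim|M^\circ|+|M|_\perp$.
\end{lemma}

\begin{proof}
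Let $\nu_i$ be the eigenvalues of $M$, with orthonormal eigenvectors $e_i$. We label them so that $\nu_1$ is an extreme eigenvalue farthest from the middle one. Then $|\nu_1-\nu_j|\gtrsim|M^\circ|$ for $j=2,3$. The numbers $p_i=\Pi e_i\cdot e_i\in[0,1]$ add up to two, so $p_2+p_3\ge1$ and
\[
|\Pi(M-\nu\Id)|^2=\sum_ip_i(\nu_i-\nu)^2\ge\frac12\sum_{i<j}p_ip_j(\nu_i-\nu_j)^2\gtrsim p_1|M^\circ|^2 .
\]
Integrating in $w$ gives $\Gamma[h]\gtrsim(A[h]e_1\cdot e_1)|M^\circ|^2$. The second claim follows from $\frac13(\tr M)\Pi=\Pi M-\Pi M^\circ$.
\end{proof}

\section{Local upper bounds for the Fisher information}\label{s:fisher}

In the next two lemmas, $g$ is a function with $\sqrt g\in C_c^\infty(\R^3)$ and mass $m$. The weight is $\phi=\zeta^2$, where $0\le\zeta\in C_c^\infty(\R^3)$ and $g>0$ on $\supp\zeta$. We write $\xi=\grad\log g$ and $M=D^2\log g$, and $\Gamma[h]$ stands for $\Gamma[h](v,M(v))$. The derivative of $\I_\phi$ in a direction $\dot g$ is
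\[ \I_\phi'(g)\,\dot g=\int_{\R^3}\phi\,\big(2\xi\cdot\grad\dot g-|\xi|^2\dot g\big)\dd v .\]

\subsection{Nearby and distant collisions}

We use the following inequality of Guillen and Silvestre \cite{GS}, which is also recalled in \cite[Sections 2.3 and 3]{Ji}. Let $e_1,e_2,e_3$ be the standard basis and $L_k=(e_k\times\sigma)\cdot\grad_\sigma$. Every smooth, positive, even function $G$ on $S^2$ satisfies
\begin{equation}\label{e:GS}
\sum_{j,k}\int_{S^2}G\,(L_jL_k\log G)^2\dd\sigma\ge\frac{19}4\sum_k\int_{S^2}G\,(L_k\log G)^2\dd\sigma .
\end{equation}

The next lemma is the main computation of the article. Its error term involves neither second derivatives of $g$ nor any ellipticity constant.

\begin{lemma}\label{l:near}
There are constants $c,C>0$, depending on $\gamma$ only, such that
\[
\I_\phi'(g)\,Q(g,g)+c\int\phi\,g\,\Gamma[g]\dd v\le C\big(\|\grad\zeta\|_{L^\infty}^2+\|D^2\phi\|_{L^\infty}\big)\,m^{1-\kappa/2}\,\I(g)^{1+\kappa/2}.
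\]
\end{lemma}

\begin{proof}
By homogeneity, we assume $\|\grad\zeta\|_{L^\infty}^2+\|D^2\phi\|_{L^\infty}=1$. It suffices to prove the inequality for $g+\eps e^{-|v|^2}$, since the left-hand side converges as $\eps\to0$ and $\I$ is subadditive. So we assume instead that $g$ is smooth, positive, and Gaussian outside a compact set.

Let $F=gg_*$, $u=\log F$, $\alpha=|z|^\gamma$ and $\E=m^{1-\kappa/2}\I(g)^{1+\kappa/2}$. Gradients of functions of $(v,w)$ are taken in $\R^6$, so that $\grad u=(\xi,\xi_*)$. By \eqref{e:potentials},
\begin{equation}\label{e:errors}
\iint\alpha|z|^2F|\grad u|^2+\int b[g]\,|\grad g|\lesssim\E .
\end{equation}

\emph{Step 1: the lifted identity.} Let $\Omega_k=(e_k\times z)\cdot(\grad_v-\grad_w)$. It is the derivative along the linear vector field on $\R^6$ with the antisymmetric matrix
\[ \mathsf B_k=\begin{pmatrix}\mathsf R_k&-\mathsf R_k\\-\mathsf R_k&\mathsf R_k\end{pmatrix},\qquad \mathsf R_ky=e_k\times y .\]
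It is tangent to the \emph{collision spheres}, on which $v+w$ and $|z|$ are constant, and it acts there as $2L_k$ in the variable $\sigma=\hat z$. Set $X_k=\Omega_ku$, so that $X=z\times(\xi-\xi_*)$. Set also $S=\diag(\phi\,\Id,\phi_*\Id)$ and
\[ \D=\sum_k\iint\alpha F\,S\grad X_k\cdot\grad X_k=\iint\alpha F\big(\phi|\grad_vX|^2+\phi_*|\grad_wX|^2\big).\]

We have $Q(g,g)=\sum_k\int\alpha\,\Omega_k^2F\dd w$. Fix $k$ and drop it from the notation. With $Y=\alpha X$, we can write $\alpha\Omega^2F=\Omega(FY)=F(\Omega Y+XY)$. By the symmetry between $v$ and $w$, the quantity $2\I_\phi'(g)Q(g,g)$ is the sum over $k$ of
\[ J=\iint2F\,S\grad u\cdot\grad(\Omega Y+XY)+\Omega(FY)\,S\grad u\cdot\grad u .\]
Since $X=O(|z|^2)$ locally, all the integrands below are at most of order $|z|^{-2}$ near the diagonal. Integration by parts along $\Omega$ takes place on the collision spheres and produces no boundary terms.

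For a field of symmetric matrices $T$, let $T'=\Omega T+T\mathsf B-\mathsf BT$. Since $\Omega\grad p=\grad\Omega p+\mathsf B\grad p$, we have
\[ \Omega(T\grad p\cdot\grad q)=T\grad\Omega p\cdot\grad q+T\grad p\cdot\grad\Omega q+T'\grad p\cdot\grad q .\]
This and $FX=\Omega F$ give
\begin{align*}
\iint\Omega(FY)\,S\grad u\cdot\grad u&=-\iint FY\,(2S\grad X\cdot\grad u+S'\grad u\cdot\grad u),\\
\iint FX\,S\grad u\cdot\grad Y&=-\iint F\,(S\grad X\cdot\grad Y+S\grad u\cdot\grad\Omega Y+S'\grad u\cdot\grad Y),\\
\iint FY\,S'\grad u\cdot\grad u&=-\iint\alpha F\,(2S'\grad X\cdot\grad u+S''\grad u\cdot\grad u).
\end{align*}
We substitute these identities in $J$ and sum over $k$. The result is
\begin{equation}\label{e:lifted}
2\I_\phi'(g)Q(g,g)=-2\D+J_1+J_2+J_3,
\end{equation}
where
\[
J_1=-2\sum_k\iint FX_k\,S\grad X_k\cdot\grad\alpha,\quad J_2=-2\sum_k\iint FX_k\,S_k'\grad u\cdot\grad\alpha,\quad J_3=\sum_k\iint\alpha F\,S_k''\grad u\cdot\grad u .
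\]

\emph{Step 2: what the dissipation controls.} Let $\eta=\xi-\xi_*$ and $\nu=\hat z\cdot\eta/|z|$. The derivative of $X$ with respect to $v$ in a direction $e$ is $\partial_eX=e\times\eta+z\times Me$. Therefore
\[
\hat z\cdot\partial_eX=-\frac{e\cdot X}{|z|},\qquad \hat z\times\partial_eX=-|z|\,\Pi(M-\nu\Id)e-(\hat z\cdot e)\,\Pi\eta .
\]
The first identity gives $|\Pi\eta|=|X|/|z|\le|\grad_vX|$. The second one then gives $|z||\Pi(M-\nu\Id)|\le2|\grad_vX|$. Using the symmetry in $v$ and $w$, and \eqref{e:errors}, we deduce
\begin{equation}\label{e:coercive}
\int\phi\,g\,\Gamma[g]\lesssim\D,\qquad \iint\alpha F(\zeta+\zeta_*)|X||\grad u|\lesssim\sqrt{\D\E}.
\end{equation}

\emph{Step 3: the terms $J_1$ and $J_2$.} We have $\grad\alpha=\sqrt2\gamma\alpha|z|^{-1}n$, where $n=(\hat z,-\hat z)/\sqrt2$ is a unit vector normal to the collision spheres. Moreover,
\[ |\grad X|^2\ge|n\cdot\grad X|^2+\frac1{2|z|^2}\sum_{j,k}(\Omega_jX_k)^2 .\]
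The function $F$ is even on each collision sphere, so \eqref{e:GS} gives $\sum_{j,k}\int F(\Omega_jX_k)^2\ge19\int F|X|^2$ there.

Let $\bar\zeta(v,w)$ be the minimum of $\zeta$ on the sphere in $\R^3$ with diameter $[v,w]$. It is constant on collision spheres, and both $\zeta-\bar\zeta$ and $\zeta_*-\bar\zeta$ lie in $[0,|z|]$. We write $S=\bar\zeta^2\Id+(S-\bar\zeta^2\Id)$ in $J_1$. Since $|\gamma|\le3$ and $12\le\frac32\cdot\frac{19}2$, the first part contributes at most
\[
\iint\alpha F\bar\zeta^2\,6\sqrt2\,\frac{|X|}{|z|}\,|n\cdot\grad X|\le\iint\alpha F\bar\zeta^2\Big(\frac32|n\cdot\grad X|^2+12\frac{|X|^2}{|z|^2}\Big)\le\frac32\D .
\]
For the second part we use $|(S-\bar\zeta^2\Id)\grad X_k|\le2|z||S^{1/2}\grad X_k|$ and $|X|\le2|z||\grad u|$. It contributes $O(\sqrt{\D\E})$.

A direct computation gives
\[
S_k'=\Omega_kS+(\phi-\phi_*)\mathsf C_k,\qquad \mathsf C_k=\begin{pmatrix}0&-\mathsf R_k\\ \mathsf R_k&0\end{pmatrix}.
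\]
In particular $|S_k'|\lesssim|z|(\zeta+\zeta_*)$, and \eqref{e:coercive} applies to $J_2$. Altogether,
\begin{equation}\label{e:J12}
J_1+J_2\le\tfrac32\D+C\sqrt{\D\E}.
\end{equation}

\emph{Step 4: the term $J_3$.} Differentiating once more,
\[ S_k''=\Omega_k^2S+2\,\Omega_k(\phi-\phi_*)\,\mathsf C_k+2(\phi-\phi_*)\diag(\mathsf R_k^2,-\mathsf R_k^2).\]
Here $\sum_k\mathsf R_k^2=-2\Id$ and $\sum_k\Omega_k^2\phi=|z|^2\Pi:D^2\phi-4z\cdot\grad\phi$. Also $\Omega_k(\phi-\phi_*)=e_k\cdot(z\times(\grad\phi+\grad\phi_*))$ and $\mathsf C_k\grad u\cdot\grad u=2e_k\cdot(\xi\times\xi_*)$. We use $\phi-\phi_*=z\cdot\grad\phi+O(|z|^2)$, the symmetry in $v$ and $w$, and \eqref{e:errors} to get
\begin{equation}\label{e:J3}
J_3=8\iint\alpha\,(z\times\grad\phi)\cdot(\grad g\times\grad g_*)-16\iint\alpha F\,(z\cdot\grad\phi)|\xi|^2+O(\E).
\end{equation}

Let $V=(\alpha z)*g$, so that $|V|\le b[g]$. The first integral in \eqref{e:J3} is a linear combination of the terms
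\[
\int\partial_n\phi\,(\partial_ig\,\partial_jV_l-\partial_jg\,\partial_iV_l)=\int V_l\,(\partial_{in}\phi\,\partial_jg-\partial_{jn}\phi\,\partial_ig)=O(\E).
\]
For the second integral, let $\Xi=\hat z\otimes\hat z-\frac13\Id$. Since $g\,\xi\otimes\xi=D^2g-gM$ and $\Xi$ is traceless,
\[ \tfrac23\,g|\xi|^2=g|\Pi\xi|^2+\Xi:D^2g-g\,\Xi:M^\circ .\]
We estimate the contributions of these three terms in order.

In the first one, we symmetrize and use $|\Pi\xi|^2-|\Pi\xi_*|^2=\Pi\eta\cdot(\xi+\xi_*)$, $|z||\Pi\eta|=|X|$, $|\grad\phi|\le2\zeta$ and \eqref{e:coercive}:
\[
\iint\alpha F(z\cdot\grad\phi)|\Pi\xi|^2=\frac12\iint\alpha F(z\cdot\grad\phi)\big(|\Pi\xi|^2-|\Pi\xi_*|^2\big)+O(\E)=O(\sqrt{\D\E}+\E).
\]
In the second one, the kernel $K_{ijl}(z)=\alpha\,\Xi_{ij}z_l$ is odd, symmetric in $i$ and $j$, and bounded by $|z|^{-1-\kappa}$. We integrate by parts and symmetrize:
\[
\int\partial_l\phi\,\partial_{ij}g\,(K_{ijl}*g)=-\int\partial_{il}\phi\,\partial_jg\,(K_{ijl}*g)-\frac12\iint K_{ijl}\,(\partial_l\phi-\partial_l\phi_*)\,\partial_jg\,\partial_ig_*=O(\E).
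\]
By Lemmas \ref{l:drift} and \ref{l:algebra} and by \eqref{e:coercive}, the third one is bounded by a multiple of
\[
\int\zeta\,g\,b[g]\,|M^\circ|\le\Big(\int\phi\,g\,\lambda[g]|M^\circ|^2\Big)^{1/2}\Big(\int\frac{g\,b[g]^2}{\lambda[g]}\Big)^{1/2}\lesssim\sqrt{\D\E}.
\]

Hence $J_3=O(\sqrt{\D\E}+\E)$. With \eqref{e:lifted} and \eqref{e:J12}, this gives $2\I_\phi'(g)Q(g,g)\le-\frac14\D+C\E$. The lemma follows from \eqref{e:coercive}.
\end{proof}

Distant collisions act as a linear operator with smooth coefficients.

\begin{lemma}\label{l:far}
Let $h\ge0$ vanish within distance $d\in(0,1]$ of $\supp\zeta\subset B_4$, and assume $\int h\jb w^{-\kappa}\dd w\le2$. Then
\[
\I_\phi'(g)\,Q(h,g)+\frac12\int\phi\,g\,\big(\Gamma[h]+a[h]\,|M|_\perp^2\big)\dd v\lesssim d^{-4}\|\phi\|_{C^2}\big(\I(g)+m\big).
\]
\end{lemma}

\begin{proof}
Write $A=A[h]$ and $\bar c=\bar c[h]$. On $\supp\zeta$, the derivatives of $A$ of order at most three are $O(d^{-4})$. Let $G=\tr(MAM)=\int h_*|z|^{-\kappa}|\Pi M|^2\dd w$. It dominates both $\Gamma[h]$ and $a[h]|M|_\perp^2$. For $\dot g=A:D^2g+\bar cg$ we have
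\[
2\xi\cdot\grad\dot g-|\xi|^2\dot g=-2gG+A:D^2(g|\xi|^2)+\bar c\,g|\xi|^2+2\grad\bar c\cdot\grad g+2\xi_k\,\partial_kA_{ij}\,\partial_{ij}g .
\]
We multiply by $\phi$ and integrate by parts, twice in the second term and once in the last one. Apart from $-2\int\phi gG$, every term is bounded as in the statement, except for $-2\int\phi\,g\,\xi_iM_{jk}\partial_kA_{ij}$. Now
\[
M_{jk}\,\partial_{z_k}\big(|z|^{-\kappa}\Pi_{ij}\big)=|z|^\gamma\big((\gamma+1)\,\Pi Mz-\tr(\Pi M)\,z\big)_i ,
\]
so $|M_{jk}\partial_kA_{ij}|^2\lesssim d^{-3}G$. The exceptional term is therefore at most $\int\phi gG+Cd^{-3}\I_\phi(g)$.
\end{proof}

\subsection{The interior estimate}

\begin{prop}\label{p:fisher}
Let $f$ be a solution on $[-\tau,0]$ and let $m,\delta>0$. Assume that, at every time,
\[
\int_{\R^3}f\jb v^{-\kappa}\dd v\le2,\qquad \int_{B_1}f\dd v\ge m,\qquad \int_{|v|>4}f\jb v^{-\kappa}\dd v\ge\delta .
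\]
Let $\Lambda\ge1$ satisfy
\begin{equation}\label{e:window}
\frac1\Lambda\Big(\frac1\delta+\Big(\frac\Lambda m\Big)^\beta\Big)\le\tau\le\Lambda^{-\kappa/2}.
\end{equation}
Then $\int_{B_1}|\grad f|^2/f\dd v\lesssim\Lambda$ at time $t=0$.
\end{prop}

\begin{proof}
Let $M=D^2\log f$, $p=1+\kappa/2$ and $q=2-\beta=4/(3-\kappa)$. Note that $p<q$. For $\rho\in[1,4]$, set
\[
y_\rho(t)=1+\frac1\Lambda\int_{B_\rho}\frac{|\grad f|^2}f,\qquad D_\rho(t)=\frac\tau\Lambda\int_{B_\rho}f\big(\lambda[f]|M^\circ|^2+\delta|M|_\perp^2\big),\qquad Z(\rho)=\frac1\tau\int_{-\rho\tau/4}^0y_\rho^q\dd t .
\]
Let $1\le\rho<\rho'\le4$. We write $C_*$ for any constant of the form $C(\rho'-\rho)^{-C}$. We split $[\rho,\rho']$ into three equal parts at $\rho_1<\rho_2$. We take standard cutoffs $\zeta$ and $\chi$, equal to one on $B_\rho$ and $B_{\rho_2}$, and supported in $B_{\rho_1}$ and $B_{\rho'}$ respectively. Let $\phi=\zeta^2$, $g=\chi^2f$ and $h=f-g$. Then
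\[ m\le\int g\lesssim1,\qquad \I(g)\le C_*\Lambda y_{\rho'},\qquad a[h]\gtrsim\delta\ \text{ in }B_4 .\]

Near $\supp\zeta$ we have $f=g$ and $f_t=Q(g,g)+Q(h,g)$. We add the inequalities of Lemmas \ref{l:near} and \ref{l:far}, and use $\Gamma[g]+\Gamma[h]=\Gamma[f]\gtrsim\lambda[f]|M^\circ|^2$. Since $\tau\Lambda^{\kappa/2}\le1$, we obtain
\[ \frac\tau\Lambda\,\frac{\mathrm d}{\mathrm dt}\I_\phi(f)+cD_\rho\le C_*y_{\rho'}^p .\]
We integrate against a cutoff in time which vanishes at $-\rho'\tau/4$ and equals one on $[-\rho\tau/4,0]$. This gives
\begin{equation}\label{e:caccioppoli}
y_\rho(0)+\frac1\tau\int_{-\rho\tau/4}^0D_\rho\dd t\le C_*Z(\rho')^{p/q}.
\end{equation}

In the opposite direction, $\I_\phi(f)=\int f\Delta\phi-\int\phi f\tr M$. By Lemma \ref{l:algebra}, Cauchy--Schwarz, Lemma \ref{l:ellipticity}(b) and \eqref{e:window},
\[
\Big(\int\phi f|M|\Big)^2\lesssim\Big(\int\frac g{\lambda[g]}+\frac1\delta\Big)\frac\Lambda\tau D_{\rho'}\le C_*\Lambda^2y_{\rho'}^\beta D_{\rho'} .
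\]
Thus $y_\rho^2\le C_*(1+y_{\rho'}^\beta D_{\rho'})$. Since $\beta/2+q/2=1$, Young's inequality gives
\begin{equation}\label{e:reverse}
y_\rho^q\le\tfrac14y_{\rho'}^q+C_*(1+D_{\rho'}).
\end{equation}

Let $\bar\rho$ be the midpoint of $[\rho,\rho']$. We apply \eqref{e:reverse} to the pair $(\rho,\bar\rho)$ and \eqref{e:caccioppoli} to the pair $(\bar\rho,\rho')$. Since $p<q$, we get
\[ Z(\rho)\le\tfrac12Z(\rho')+C(\rho'-\rho)^{-C}.\]
We iterate this along the radii $4-2\theta^n$, where $\theta<1$ satisfies $\theta^{-C}<2$. As $Z(4)$ is finite, it follows that $Z(2)\lesssim1$. Then \eqref{e:caccioppoli} gives $y_1(0)\lesssim1$.
\end{proof}

\section{Upper bounds for the Landau equation with $\gamma\in[-3,-2)$}\label{s:bounds}

\subsection{The motion of mass}

The hypotheses of Proposition \ref{p:fisher} concern a time interval. We verify them at one time and propagate them with the weak formulation
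\begin{equation}\label{e:weak}
\frac{\mathrm d}{\mathrm dt}\int f\psi\dd v=\iint ff_*\Big(|z|^{-\kappa}\,\Pi:D^2\psi-2|z|^\gamma z\cdot(\grad\psi-\grad\psi_*)\Big)\dd w\dd v .
\end{equation}
It holds for all $\psi$ bounded in $C^2$. The expression in parentheses is $O(|z|^{-\kappa}\|D^2\psi\|_{L^\infty})$.

\begin{lemma}\label{l:transport}
Let $\varrho(v)$ be either $1$ or $\jb v$. Let $0\le\chi\le1$ be smooth, with $\varrho|\grad\chi|+\varrho^2|D^2\chi|\le C_0$. Then, for some $C=C(\gamma,C_0)$,
\[ \Big|\frac{\mathrm d}{\mathrm dt}\int f\chi^{16}\varrho^{-\kappa}\dd v\Big|\le C\int f\,a[f]\,\chi^{14}\varrho^{-\kappa-2}\dd v .\]
\end{lemma}

\begin{proof}
Let $\psi=\chi^{16}\varrho^{-\kappa}$ and $\omega=\chi^{14}\varrho^{-\kappa-2}$. Then $|D^2\psi|\le C\omega$ and $|\grad\psi|\le C\chi\varrho\,\omega$. By \eqref{e:weak}, it is enough to check that $|\grad\psi-\grad\psi_*|\le C|z|(\omega+\omega_*)$. Let $c>0$ be small. If $|z|\le c\chi\varrho$, then $\omega\le C\omega(v)$ on the segment $[v,w]$ and the claim follows. The case $|z|\le c\chi_*\varrho_*$ is symmetric. In the remaining case we bound $\grad\psi$ and $\grad\psi_*$ separately.
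\end{proof}

From now on we write $\mu_r(t)=\int f(t,v)\jb{v/r}^{-\kappa}\dd v$.

\begin{lemma}\label{l:stable}
Let $f$ be a solution on $[-T,0]$ such that, for some $P\ge1$,
\begin{equation}\label{e:growth}
\mu_1(0)=1,\qquad f(t,v)\le P\,(1+\mu_1(t))\,\jb v^{5/2}.
\end{equation}
There is $c=c(\gamma)>0$ such that, for $-\min(T,cP^{-\kappa/3})\le t\le0$, we have $\frac12\le\mu_1(t)\le2$ and
\[ \Big|\frac{\mathrm d}{\mathrm dt}\Big(\int f\chi^{16}\jb v^{-\kappa}\dd v\Big)^{1/8}\Big|\le C(\gamma,\chi)\,P^{\kappa/3}.\]
Here $\chi$ is any nonzero smooth function with $0\le\chi\le1$ and compactly supported gradient.
\end{lemma}

\begin{proof}
The mass of $f$ in $B_1(v)$, and the contribution of $|z|>1$ to $a[f](v)$, are both $O(\jb v\mu_1)$. Applying \eqref{e:potentials} to the restriction of $f$ to $B_1(v)$, we get $a[f]\lesssim P^{\kappa/3}(1+\mu_1)\jb v^2$. Lemma \ref{l:transport} with $\chi=1$ gives $|\mu_1'|\lesssim P^{\kappa/3}(1+\mu_1)\mu_1$, which proves the first claim. The second one follows from the same lemma and H\"older's inequality.
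\end{proof}

\subsection{A local maximum principle}

Distant mass provides diffusion in two directions. On an upper level set of $f$, Lemma \ref{l:ellipticity} provides the third.

\begin{lemma}\label{l:degiorgi}
Let $f$ be a solution on $[-1/P,0]$ which satisfies \eqref{e:growth}. Then
\[ f(0,0)\le C(\gamma,P)\,m^{1/5},\qquad\text{where }m=\max_{-1/P\le t\le0}\int_{B_2}f(t,v)\dd v .\]
\end{lemma}

\begin{proof}
In this proof, constants depend on $\gamma$ and $P$. We may assume $m\le1/4$. By Lemma \ref{l:stable}, there is $\tau\approx1$ such that $\frac12\le\mu_1\le2$ on $[-\tau,0]$. For these times, $A=A[f]$, $\dv A$ and $\bar c=\bar c[f]$ are $O(1)$ in $B_1$, and
\begin{equation}\label{e:outside}
\frac14\le\int_{|w|>2}f(t,w)\jb w^{-\kappa}\dd w\le2 .
\end{equation}

Fix such a time. Let $U\ge0$ be Lipschitz and supported in $B_1$, and suppose that $f\ge k>0$ on $G=\{U>0\}$. We claim that
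\begin{equation}\label{e:FK}
\int U^2\lesssim k^{-1/3}|G|^{1/9}\,\mathcal Q(U),\qquad\text{where }\mathcal Q(U)=\int A\grad U\cdot\grad U+U^2 .
\end{equation}
Let $|w|>2$, and let $\Sigma$ be a sphere centered at $w$ which meets $B_1$. Its radius is at least one. Integrating along outward rays, we get $\int_\Sigma U\le\|\grad U\|_{L^1}$. The embedding $W^{1,1}(\Sigma)\subset L^2(\Sigma)$, applied to $U^{3/2}$, gives $\int_\Sigma U^3\lesssim\int_\Sigma U\int_\Sigma(|\grad_\Sigma U|^2+U^2)$. We integrate over the radius and obtain
\[ \int U^3\dd v\lesssim\|\grad U\|_{L^1}\int|\Pi(v-w)\grad U|^2+U^2\dd v .\]
Averaging in $w$ with the weight in \eqref{e:outside} yields $\int U^3\lesssim\|\grad U\|_{L^1}\mathcal Q(U)$. Since $\lambda[f]\ge k\lambda[\mathbf 1_G]$, Lemma \ref{l:ellipticity}(a) gives
\[ \|\grad U\|_{L^1}^2\le\mathcal Q(U)\int_G\frac1{\lambda[f]}\lesssim k^{-1}|G|^{-2/3}\mathcal Q(U).\]
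These two inequalities and $\|U\|_{L^2}^2\le|G|^{1/3}\|U\|_{L^3}^2$ prove \eqref{e:FK}.

The rest is De Giorgi's iteration. For $k>0$ and $n\geq0$, let
\[ k_n=(2-2^{-n})k,\quad \rho_n=\tfrac12(1+2^{-n}),\quad Z_n=(-\rho_n\tau,0]\times B_{\rho_n},\quad V_n=\iint_{Z_n}(f-k_n)_+^2 .\]
Let $\zeta$ be a standard cutoff, equal to one on $Z_{n+1}$ and vanishing outside $Z_n$. With $u=(f-k_{n+1})_+$ and $U_n=\zeta u$, the equation gives
\[
\frac{\mathrm d}{\mathrm dt}\int U_n^2+2\int A\grad U_n\cdot\grad U_n=\int u^2\big(\partial_t\zeta^2+2A\grad\zeta\cdot\grad\zeta+\dv A\cdot\grad\zeta^2\big)+\int\zeta^2\bar c\,(2fu-u^2).
\]
We have $f\le2^{n+2}(f-k_n)$ wherever $u>0$. Therefore $\sup_t\int U_n^2+\int\mathcal Q(U_n)\dd t\le C^{n+1}V_n$. On the set $\{U_{n+1}>0\}$ we have $U_n\ge2^{-n-2}k$, so each time slice of this set has measure at most $C^{n+1}V_n/k^2$. By \eqref{e:FK} and $V_{n+1}\le V_n$,
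\[ V_{n+2}\le\iint U_{n+1}^2\le C^{n+1}\big(V_n/k^5\big)^{1/9}V_n .\]
Thus $V_n\to0$ if $V_0/k^5$ is small enough. Since $V_0\lesssim m$, we can take $k=Cm^{1/5}$, and then $f(0,0)\le2k$.
\end{proof}

\subsection{The choice of scale}

The following proposition is the central estimate, in normalized variables. Its second hypothesis says that distant particles produce a diffusion of size at least $1/T$ during a time $T$. The conclusion says that no tall peak can survive it.

\begin{prop}\label{p:peak}
Let $C_0,K\ge1$, $R\ge8$ and $0<T\le C_0R^\kappa$. Let $f$ be a solution on $[-T,0]$ with $\mu_1(0)=1$. Assume that, for all $t\in[-T,0]$,
\begin{gather}
f(t,v)\le C_0K\mu_r(t)\jb{v/r}^{5/2}\qquad\text{for all }v\in\R^3,\ 1\le r\le R,\label{e:H1}\\
\int_{|w|>R}f(t,w)|w|^{-\kappa}\dd w\ge\frac1{C_0T}.\label{e:H2}
\end{gather}
If $f(0,0)\ge K/2$, then $K\le C(\gamma,C_0)$.
\end{prop}

\begin{proof}
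In this proof, constants depend on $\gamma$ and $C_0$. Define $N$ by $K=N^{3-\kappa}$. We assume that $N$ is large and reach a contradiction. From \eqref{e:H2} and $\mu_1(0)=1$ we get $T\gtrsim1$. Since $K^{-\kappa/3}\ge N^{-1}$, Lemma \ref{l:stable} shows that $\frac12\le\mu_1\le2$ on $[-N^{-2},0]$.

\emph{Step 1: the peak carries mass.} For $s\le1$ we have $s^\kappa\le\mu_s(0)\le1$. By continuity, there is $s\in[N^{-1},K^{-1/3}]$ with $\mu_s(0)=Ks^3$. The rescaling at $(0,0)$ with length $s$ and mass $Ks^3$ is
\[ \tilde f(t,v)=K^{-1}f(K^{-1}s^{\kappa-1}t,sv).\]
Since $K^{-1}s^{\kappa-1}\le N^{-2}$, \eqref{e:H1} with $r=1$ gives $\tilde f\le2C_0\jb v^{5/2}$ on $[-1,0]$. Also $\tilde f(0,0)\ge1/2$. By Lemma \ref{l:degiorgi}, there is $t_1\in[-N^{-2},0]$ such that
\begin{equation}\label{e:lump}
\int_{B_{2s}}f(t_1,v)\dd v\gtrsim Ks^3\ge N^{-\kappa}.
\end{equation}

\emph{Step 2: a scale at which the outside mass is felt.} Let $\omega(\rho)=\int_{|w|>8\rho}f(t_1,w)|w|^{-\kappa}\dd w$ for $\rho\in\{1,2,4,\dots\}$. By \eqref{e:H2}, $\omega(\rho)\gtrsim1/T\gtrsim R^{-\kappa}$ whenever $\rho\le R/8$. So there is a constant $c_0>0$ such that the largest such $\rho$ satisfies
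\[ \omega(\rho)\ge c_0\rho^{-3/2}.\]
Let $r$ be the smallest element of $\{1,2,4,\dots\}$ which satisfies this inequality. Since $\omega$ is nonincreasing and $\omega(1)\lesssim1$, we have $\omega(\rho)\lesssim\rho^{-3/2}$ for all $\rho\le r$, including $\rho=r$. It follows that $T\gtrsim r^{3/2}$, and that
\[
\frac12\le\mu_r(t_1)\lesssim\mu_1(t_1)+\sum_{\rho\le r}\rho^\kappa\omega(\rho)\lesssim1 .
\]

\emph{Step 3: the Fisher information at scale $r$.} Let $\hat f$ be the rescaling at $(t_1,0)$ with length $r$ and mass $\mu_r(t_1)$. It is defined on a backward time interval of length $\gtrsim r^{-1/2-\kappa}$. By \eqref{e:H1}, it satisfies \eqref{e:growth} with $P\approx Kr^3$. At time zero,
\begin{equation}\label{e:hatmass}
\int_{B_{2s/r}}\hat f\gtrsim Ks^3\ge N^{-\kappa},\qquad \int_{|v|>8}\hat f\jb v^{-\kappa}\gtrsim r^{\kappa-3/2},
\end{equation}
and $2s/r\le1/2$. Set
\[ \tau=K^{-\kappa/3}N^{-1/7}r^{-1/2-\kappa},\qquad\text{so that}\qquad\tau P^{\kappa/3}\lesssim N^{-1/7}r^{-1/2}.\]
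For $N$ large, Lemma \ref{l:stable} applies to $\hat f$ on $[-\tau,0]$. We use it with two cutoffs. One equals one on $B_{1/2}$ and vanishes outside $B_1$. The other vanishes on $B_4$ and equals one outside $B_8$. By \eqref{e:hatmass}, the eighth roots in that lemma are $\gtrsim N^{-1/8}$ and $\gtrsim r^{-3/16}$ at time zero. They change by $O(N^{-1/7}r^{-1/2})$ on $[-\tau,0]$. Hence $\hat f$ satisfies the first three hypotheses of Proposition \ref{p:fisher} with $m\approx N^{-\kappa}$ and $\delta\approx r^{\kappa-3/2}$.

Let $\Lambda=\eps N^{2-\kappa}r^2$, with $\eps\in(0,1)$ to be chosen. We check \eqref{e:window}. The upper bound on $\tau$ holds because $K^{-\kappa/3}\le N^{-\kappa(2-\kappa)/2}$. For the lower bound we use
\begin{gather*}
2-\kappa-2\beta=\frac{2-\kappa+\kappa^2}{3-\kappa}\ge\frac12,\\
2-\kappa-2\beta-\frac{\kappa(3-\kappa)}3=\frac{6-12\kappa+9\kappa^2-\kappa^3}{3(3-\kappa)}\ge\frac{6-12\kappa+8\kappa^2}9\ge\frac16 .
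\end{gather*}
They give
\[
\frac1\Lambda\Big(\frac1\delta+\Big(\frac\Lambda m\Big)^\beta\Big)\lesssim\frac{r^{3/2-\kappa}+(Nr)^{2\beta}}{\eps N^{2-\kappa}r^2}\lesssim\eps^{-1}K^{-\kappa/3}N^{-1/6}r^{-1/2-\kappa}=\eps^{-1}N^{-1/42}\tau .
\]
So $\Lambda\ge1$ and \eqref{e:window} hold if $N$ is large in terms of $\eps$. Proposition \ref{p:fisher} and Sobolev's inequality give $\|\hat f(0,\cdot)\|_{L^3(B_1)}\lesssim\Lambda$, with a constant independent of $\eps$. By \eqref{e:hatmass} and H\"older's inequality,
\[ Ks^3\lesssim(s/r)^2\Lambda=\eps N^{2-\kappa}s^2 .\]
However, $Ks\ge N^{2-\kappa}$. This is a contradiction if we fix $\eps$ small and then take $N$ large.
\end{proof}

We return to the original variables. Let
\[ \M_\rho(t,v)=\int_{\R^3}f(t,w)\jb{(v-w)/\rho}^{-\kappa}\dd w .\]
It increases with $\rho$, whereas $\rho^{-3}\M_\rho$ decreases. Both main theorems follow from the next pointwise estimate.

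\begin{thm}\label{t:pointwise}
Let $f$ be a solution with $\int\jb v^2f\dd v\le E_0$ which satisfies \eqref{e:ND}, with $r_0\le 1$, for all $t\in[0,T_1]$, where $T_1\le1$. There are $c_1\in(0,1)$ and $C$, depending on $\gamma$, $E_0$, $r_0$ and $m_0$ only, such that
\[
f(t,v)\le C\,\ell^{-3}\,\M_\ell(t,v)^{4/5}\Big(\max_{t/2\le t'\le t}\int_{B_{2\ell}(v)}f(t',w)\dd w\Big)^{1/5},\qquad \ell=\ell(t,v):=\frac{c_1}8\sqrt{t\jb v^{-\kappa}},
\]
for all $t\in(0,T_1]$ and $v\in\R^3$.
\end{thm}

\begin{proof}
Constants depend on $\gamma$, $E_0$, $r_0$ and $m_0$. Take $R_0\ge1$ with $E_0R_0^{-2}\le m_0/2$, and let $c_1=r_0/(3R_0)$. If $|v|\le2R_0$, then $c_1\jb v\le r_0$. Otherwise $B_{c_1\jb v}(v)$ does not meet $B_{R_0}$. In both cases $f$ has mass at least $m_0/2$ in $B_{R_0}\setminus B_{c_1\jb v}(v)$. Thus
\begin{equation}\label{e:background}
\int_{|z|>c_1\jb v}f(t,w)|z|^{-\kappa}\dd w\gtrsim\jb v^{-\kappa}.
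\end{equation}
In particular $\ell^{-3}\M_\ell\gtrsim\ell^{\kappa-3}\jb v^{-\kappa}\ge1$. Since $f$ is bounded, there is a smallest number $K\ge1$ such that
\[ f(t,v)\le K\,\ell(t,v)^{-3}\M_{\ell(t,v)}(t,v)\qquad\text{in }(0,T_1]\times\R^3 .\]

Fix $(t_0,v_0)$ in this set, and let $\ell_0=\ell(t_0,v_0)$ and $\M=\M_{\ell_0}(t_0,v_0)$. Let $t\in[t_0/2,t_0]$, $\ell_0\le\rho\le c_1\jb{v_0}$, $v\in\R^3$ and $x=\jb{(v-v_0)/\rho}$. Then $\jb v\le2x\jb{v_0}$, so $\ell(t,v)\ge\ell':=\ell_0(4x)^{-1/2}$. Also $\ell'\le\rho$ and $\M_\rho(t,v)\le2x\M_\rho(t,v_0)$. Therefore
\begin{equation}\label{e:envelope}
f(t,v)\le K\ell'^{-3}\M_{\ell'}(t,v)\le16\,K\ell_0^{-3}x^{5/2}\M_\rho(t,v_0).
\end{equation}

Consider the rescaling at $(t_0,v_0)$ with length $\ell_0$ and mass $\M$, and set
\[ R=\frac{c_1\jb{v_0}}{\ell_0}\ge8,\qquad T=\frac{t_0\M}{2\ell_0^{2+\kappa}}\approx\M R^\kappa\lesssim R^\kappa .\]
It has $\mu_1(0)=1$. Inequalities \eqref{e:envelope} and \eqref{e:background} become \eqref{e:H1} and \eqref{e:H2}, with $C_0\lesssim1$. If $K>1$, we can choose $(t_0,v_0)$ so that the rescaled function is at least $K/2$ at the origin. Proposition \ref{p:peak} then gives $K\lesssim1$.

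Now let $(t_0,v_0)$ be arbitrary. The rescaled function satisfies \eqref{e:growth} on $[-T,0]$ with $P\lesssim1$, and $T\gtrsim1$ by \eqref{e:H2}. After increasing $P$ so that $1/P\le T$, Lemma \ref{l:degiorgi} gives the statement.
\end{proof}

\subsection{Proofs of the main results}

Under the hypotheses of Theorem \ref{t:pointwise}, and with constants as there, let
\[ n=n(t,v)=\max_{t/2\le t'\le t}\int_{|z|<\jb v/2}f(t',w)\jb{z/\ell}^{-\kappa}\dd w .\]
The energy bound gives $n\lesssim\jb v^{-2}$. The mass in $B_{2\ell}(v)$ is $O(n)$, and $\M_\ell\lesssim n+(\ell/\jb v)^\kappa$. Hence
\[
f(t,v)\lesssim\ell^{-3}\Big(n+(\ell/\jb v)^{4\kappa/5}\jb v^{-2/5}\Big)\approx t^{-3/2}\Big(\jb v^{3\kappa/2}n+t^{2\kappa/5}\jb v^{(7\kappa-4\kappa^2-4)/10}\Big).
\]
The last exponent is negative and $\jb v\lesssim n^{-1/2}$. We conclude that
\begin{equation}\label{e:final}
f(t,v)\lesssim t^{-3/2}\big(n^{1-3\kappa/4}+t^{2\kappa/5}\big)\lesssim t^{-3/2}\qquad\text{for }0<t\le T_1 .
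\end{equation}

\begin{proof}[Proof of Theorem \ref{t:main}]
Constants depend on $\gamma$, $M_1$, $E_0$ and $H_0$. It is standard that the hypotheses give $\int f\log(1+f)\dd v\lesssim1$ at all times. Splitting according to whether $f\le\rho^{-1}$, we get
\begin{equation}\label{e:equi}
\int_{B_\rho(v)}f(t,w)\dd w\lesssim\frac1{\log(2/\rho)}\qquad\text{for }0<\rho\le1 .
\end{equation}
So \eqref{e:ND} holds at all times, with $m_0=M_1/2$ and some $r_0\approx1$. For $t\le1$, we split the integral defining $n$ at $|z|=t^{1/4}$. By \eqref{e:equi}, $n\lesssim1/\log(2/t)+t^{\kappa/4}$. Since $1-3\kappa/4=(10+3\gamma)/4$, the result follows from \eqref{e:final}. For $t>1$ we apply this bound to the solution starting at time $t-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:noentropy}]
Constants depend on $\gamma$, $E_0$, $r_0$ and $m_0$. Let $T_1\le1$ be the largest time such that \eqref{e:ND} holds on $[0,T_1]$ with the constants $r_0/2$ and $m_0/2$. It is positive because $f$ is continuous in $L^1$. On $(0,T_1]$, \eqref{e:final} and \eqref{e:potentials} give $f\lesssim t^{-3/2}$ and $a[f]\lesssim t^{-1/2}$. We use \eqref{e:weak} with a cutoff that vanishes on $B_{r_0/2}(v)$ and equals one outside $B_{r_0}(v)$. It gives
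\[ \int_{|w-v|>r_0/2}f(T_1,w)\dd w\ge m_0-C\sqrt{T_1}\qquad\text{for all }v .\]
By the maximality of $T_1$ and the continuity in $L^1$, this forces $T_1\gtrsim1$. Then $f(T_1/2,\cdot)\lesssim1$, which bounds the entropy at that time. Theorem \ref{t:main}, applied from the time $T_1/2$, gives $f\lesssim1$ for $t\ge T_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:measure}]
By truncation and mollification, we find $0\le f_0^j\in C_c^\infty$ converging weakly to $f_0$, with uniformly bounded mass and energy. Since $f_0$ charges two disjoint closed balls, \eqref{e:ND} holds for $f_0^j$ with uniform constants when $j$ is large. The corresponding solutions $f^j$ satisfy the bound of Theorem \ref{t:noentropy} uniformly.

On compact subsets of $(0,\infty)\times\R^3$, the coefficients $A[f^j]$ and $\bar c[f^j]$ are then uniformly bounded. Moreover $\lambda[f^j]$ is uniformly positive, because a bounded function with a fixed amount of mass in a fixed ball cannot have all of that mass in a thin tube. The theorem of Krylov and Safonov \cite{KS} gives uniform local H\"older estimates for $f^j$. The coefficients inherit them. Indeed, if we split the kernels with a smooth cutoff, the part near the origin preserves local H\"older continuity, and the other part gives a function which is Lipschitz in $v$ and, by \eqref{e:weak}, in $t$.

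By the interior Schauder estimates, a subsequence converges locally uniformly, together with one derivative in $t$ and two in $v$. The energy bound gives convergence in $L^1$ for each $t>0$. So the coefficients converge, and the limit $f$ solves \eqref{e:landau}. Finally, \eqref{e:weak} gives $|\int(f^j(t,\cdot)-f_0^j)\psi|\le C\sqrt t\,\|D^2\psi\|_{L^\infty}$ for $t\le1$. Together with the energy bound, this shows that $f(t,\cdot)$ converges weakly to $f_0$.
\end{proof}

\subsection{Optimality of the rates}

The extremal configuration is a narrow bump far from the rest of the mass. Collisions within the bump conserve its energy, so only the distant particles can heat it.

\begin{prop}\label{p:sharp}
Fix $\gamma\in[-3,-2)$ and a smooth probability density $\varphi$ supported in $B_1$. There is $c>0$ such that the following holds for all sufficiently small $t_0>0$. Let $L=\log(1/t_0)$, $m\ge1/L$ and $R\ge10$, with $mR^2\le100$. Let $|v_1|=R$ and $\ell=(t_0R^{-\kappa})^{1/2}$. Then the solution with initial value
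\[ f_0(v)=\varphi(v)+m\,\ell^{-3}\varphi\Big(\frac{v-v_1}\ell\Big)\]
satisfies $\|f(t_0,\cdot)\|_{L^\infty}\ge c\,m\,R^{3\kappa/2}\,t_0^{-3/2}$.
\end{prop}

All these data have mass in $[1,2]$ and uniformly bounded energy. For $m=1/L$ their entropy is uniformly bounded as well. The choice $m=1/L$, $R=\sqrt L$ gives the lower bound $c\,t_0^{-3/2}L^{-(10+3\gamma)/4}$, so Theorem \ref{t:main} is optimal. The choice $m=1$, $R=10$ shows that Theorem \ref{t:noentropy} is optimal. The choice $m=1/L$, $R=10$ shows that the power $3/2$ cannot be lowered for data of bounded entropy supported in a fixed ball.

\begin{proof}
Constants depend on $\gamma$ and $\varphi$, and $t$ ranges over $(0,t_0]$. Theorem \ref{t:noentropy} applies with uniform constants, so $a[f]\lesssim t^{-1/2}$ by \eqref{e:potentials}.

Let $G=\R^3\setminus(B_2\cup B_1(v_1))$. Take a cutoff $\chi$ equal to one on $G$ and vanishing on $B_1\cup B_{1/2}(v_1)$. By Lemma \ref{l:transport} with $\varrho=1$, the function $y=\int f\chi^{16}$ satisfies $y'\lesssim t^{-1/2}y^{7/8}$. Since $y(0)=0$, we get $\int_Gf\lesssim t_0^4$.

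Let $\eta$ be a cutoff equal to one on $B_1(v_1)$ and supported in $B_2(v_1)$. By \eqref{e:weak}, $\int f\eta=m+O(\sqrt{t_0})$. So the mass of $f$ in $B_1(v_1)$ stays between $m/2$ and $2m$.

Finally, take $\psi=\eta|v-v_1|^2$ in \eqref{e:weak}. The expression in parentheses vanishes when $v$ and $w$ both lie in $B_1(v_1)$, and when they both lie in $B_2$. It is $O(|z|^{-\kappa})$ everywhere. Therefore
\[ \frac{\mathrm d}{\mathrm dt}\int f\psi\lesssim mR^{-\kappa}+t_0^4\,t^{-1/2}.\]
Since $\int f_0\psi\le m\ell^2$ and $m\ell^2\gtrsim t_0L^{-3/2}$, we obtain $\int f(t_0,\cdot)\psi\lesssim m\ell^2$. By Chebyshev's inequality, $f(t_0,\cdot)$ has mass at least $m/4$ in a ball of radius $C\ell$. Hence $\|f(t_0,\cdot)\|_{L^\infty}\gtrsim m\ell^{-3}$.
\end{proof}

\end{document}
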